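\documentclass[leqno,10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Cat}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\Nd}{\mathcal N}
\newcommand{\zz}{\mathsf z}
\newcommand{\hh}{\mathsf h}
\newcommand{\tr}{\mathsf t}

\begin{document}

\title[Spectrum of embedded minimal surfaces]{Embedded minimal surfaces in $\R^3$ with discrete or prescribed essential spectrum}
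\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lima, Mari, Montenegro and Vieira proved that a proper minimal submanifold of Euclidean space has Laplace spectrum $[0,\infty)$ if its density grows more slowly than every power of the radius. We show that without a condition on the density the conclusion fails completely, even for embedded surfaces in $\R^3$. We construct a connected, properly embedded minimal surface in $\R^3$ whose spectrum is discrete. More generally, for every closed set $K\subset\R$ of positive numbers we construct one whose essential spectrum is the union of the Dirichlet spectra of the flat discs of radius $t^{-1/2}$, $t\in K$. Thus the essential spectrum can be any half-line $[\lambda,\infty)$ with $\lambda>0$, a discrete set or a Cantor set, and it can be prescribed at will between its bottom $\lambda$ and $\frac52\lambda$. The last statement is false with $3$ in place of $\frac52$.
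\end{abstract}

\maketitle

\section{Introduction}

Let $M^m\to\R^n$ be a proper minimal immersion. Since $M$ is complete, its Laplacian is essentially self-adjoint on $C^\infty_c(M)$. We write $\sigma(M)$ and $\ess(M)$ for the spectrum and the essential spectrum of $-\Delta$, and we call the spectrum \emph{discrete} if $\ess(M)=\emptyset$. This paper is about how much of the spectrum is dictated by minimality. We shall use Weyl's criterion in the following form.

\begin{lemma}[\cite{DL,Don}]\label{weyl}
On a complete manifold, $\lambda\in\ess(M)$ if and only if there are real functions $u_j\in C_c^\infty(M)$, with supports leaving every compact set, such that $\|u_j\|_2=1$ and $\|\Delta u_j+\lambda u_j\|_2\to0$.
\end{lemma}

Lima, Mari, Montenegro and Vieira \cite{LMMV} set out to determine the whole spectrum of a minimal submanifold with no assumption on its curvature or topology. Let $\Theta(R)$ be the volume of $M\cap B_R$ divided by that of a flat $m$-ball of radius $R$. In Euclidean space their theorem reads
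\begin{equation}\label{lmmv}
\liminf_{R\to\infty}\frac{\log\Theta(R)}{\log R}=0\qquad\Longrightarrow\qquad\sigma(M)=[0,\infty).
\end{equation}
This covers, for example, all minimal submanifolds of finite total curvature. For recent results under hypotheses on the curvature or the index, see \cite{DLZ,Ran}.

The opposite behaviour is known for surfaces that are not proper. Yau \cite{Yau} asked whether the complete bounded minimal surfaces of Nadirashvili \cite{Nad} have discrete spectrum. Bessa, Jorge and Montenegro \cite{BJM} and Bessa, Jorge and Mari \cite{BJMa} proved that this is so when the limit set lies on the boundary of a convex body, or is small. These arguments use that the ends are confined to thin bounded regions, and they say nothing about proper surfaces. Colding, Mart\'in and Minicozzi \cite{CMM} showed that proper minimal surfaces, immersed in $\R^3$ or embedded in $\R^4$, may have very rapid area growth. Rapid growth, however, does not by itself remove any point from the spectrum.

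Properly embedded minimal surfaces in $\R^3$ form a much more rigid class. It is natural to ask whether in this class the conclusion of \eqref{lmmv} survives without its hypothesis, or at least whether $0$ must belong to the spectrum. We know of no earlier example with $\inf\sigma(M)>0$. Our first result shows that the essential spectrum can disappear altogether.

\begin{theorem}\label{thm1}
There is a connected, properly embedded minimal surface $M\subset\R^3$ with discrete spectrum. More precisely, there is a constant $C$ such that
\begin{equation}\label{main}
\int_M|x|^2u^2\le C\int_M\big(u^2+|\nabla u|^2\big)\qquad\text{for all }u\in C_c^\infty(M).
\end{equation}
In particular $\inf\sigma(M)>0$.
\end{theorem}

The second result shows that the essential spectrum can also be prescribed with great freedom. Let $\D=\{\mu_1<\mu_2<\cdots\}$ be the set of Dirichlet eigenvalues of the unit disc. Recall that $\mu_2/\mu_1=2.538\ldots$

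\begin{theorem}\label{thm2}
Let $K$ be any closed subset of $\R$ contained in $(0,\infty)$. There is a connected, properly embedded minimal surface $M\subset\R^3$ with
$$
\ess(M)=K\D:=\{t\mu:\ t\in K,\ \mu\in\D\}.
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $\lambda>0$. Each of the following holds for some connected, properly embedded minimal surface $M\subset\R^3$:
\begin{itemize}
\item[(i)] $\ess(M)=[\lambda,\infty)$;
\item[(ii)] $\ess(M)=\D$, so that $L^2(M)$ has a basis of eigenfunctions;
\item[(iii)] $\ess(M)$ is a nonempty perfect set of measure zero;
\item[(iv)] $\ess(M)\cap[0,\frac52\lambda]=F$, for any given compact set $F\subset[\lambda,\frac52\lambda]$.
\end{itemize}
For every $m\ge3$ there is a properly embedded minimal hypersurface of $\R^{m+1}$ with spectrum $[\lambda,\infty)$.
\end{corollary}

To see this, take for $K$ the half-line $[\lambda/\mu_1,\infty)$, the point $1$, a null Cantor set, and $F/\mu_1$. For the last assertion take a dilate of $M\times\R^{m-2}$, with $M$ as in Theorem \ref{thm1}.

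Some restriction on the essential spectrum is unavoidable. The following form of the Payne--P\'olya--Weinberger inequality \cite{PPW,Cheng} is proved in the Appendix. It shows that $\frac52$ cannot be replaced by $3$ in (iv).

\begin{proposition}\label{gap}
Let $M^m\to\R^n$ be a complete minimal immersion. If $\lambda\in\ess(M)$ and $(\lambda,\lambda')\cap\ess(M)=\emptyset$, then $\lambda'\le(1+4/m)\lambda$.
\end{proposition}

\begin{remark}
We do not characterize all the possible essential spectra, and we do not know the best constant in (iv), which lies between $\mu_2/\mu_1$ and $3$. Theorem \ref{thm2} does not prescribe the isolated eigenvalues. We do not treat hyperbolic space, the other case considered in \cite{LMMV}.
\end{remark}

Here is the idea of the proofs. We start from an infinite, locally finite family of coaxial catenoids, and we replace every curve of intersection by a fine Scherk tower. For the Laplacian, such a tower forces a function to have the same boundary values on the four adjacent pieces. Suppose that a sheet is crossed by a bundle of $N$ almost coincident sheets. A function which is not small along the crossing must pay for this $N$ times, so for large $N$ the bundle acts as a Dirichlet wall. We use catenoids tangent to slowly expanding spheres, each repeated far more often than all its predecessors. Every sheet is then cut by later walls into strips whose width tends to zero at infinity, and Theorem \ref{thm1} follows. For Theorem \ref{thm2} we insert some bundles late, so that a piece of each, close to a pair of discs, escapes being cut. Producing essential spectrum from a sequence of almost decoupled cells is an idea familiar from Hempel, Seco and Simon \cite{HSS}.

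Finitely many coaxial catenoids were desingularized by Kapouleas \cite{K97}. Traizet \cite{Tra} observed that one might desingularize infinitely many by induction, if a sufficiently general theorem were available. The difficulty is that the first tower destroys the rotational symmetry. A general desingularization theorem was announced by Kapouleas, with an outline of the proof \cite{K11}, and the idea of such a statement is his. We need a version for surfaces with ends in which nondegeneracy is inherited, so we prove one in Section \ref{secdes}. It rests on a two-scale expansion and on counting eigenvalues slab by slab, in the manner of Montiel and Ros \cite{MR}. Section \ref{secnet} contains the infinite construction, and Sections \ref{sec1} and \ref{sec2} the spectral analysis.

\section{Preliminaries}

\subsection{Catenoids}
We use cylindrical coordinates $(r,\vartheta,z)$, and $\mathbf e$ is the vertical unit vector. The \emph{meridian half-planes} $\{\vartheta=\mathrm{const}\}$ are identified with $\Pi=\{(r,z):r>0\}$ by the projection $\pr$. The sections of a surface by these half-planes are its \emph{meridians}. For $a>0$ and $c\in\R$ let
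$$
\Cat(a,c)=\{r\ge a,\ z=c\pm\zz_a(r)\},\qquad \zz_a(r)=a\operatorname{arccosh}(r/a),
$$
and put $\zz_a(r)=0$ for $r<a$. Then
\begin{equation}\label{holder}
\begin{gathered}
|\zz_a(r)-\zz_a(r')|\le\sqrt{2a|r-r'|},\qquad |\zz_a(r)-\zz_{a'}(r)|\le C\sqrt{r|a-a'|},\\
|\zz_a'(r)\pm\zz'_{a'}(r)|\ge|a-a'|/r\quad\text{for }r>\max(a,a').
\end{gathered}
\end{equation}
The first inequality follows from concavity. The second holds because $\zz_a(r)=r\zz_{a/r}(1)$ and $a\mapsto\zz_a(1)$ is $\frac12$-H\"older. The third follows from $\partial_a\zz_a'\ge1/r$.

A meridian of $\Cat(a,c)$ bounds a convex subset of $\Pi$ and has curvature at most $1/a$. On each of its two halves $r$ and $z$ are monotone. If $\ell$ is arclength from the waist, then $r=\sqrt{a^2+\ell^2}$ and the area element is $r\,d\ell\,d\vartheta$.

A direction $(\cos\phi,\sin\phi)$, $0<\phi<\pi$, at $(r,z)\in\Pi$ is tangent to exactly one catenoid, namely the one with $a=r\sin\phi$ and $c=z-a\operatorname{arcsinh}(\cot\phi)$. Hence distinct catenoids are transverse. On a surface which is transverse to the meridian half-planes and has nowhere horizontal meridians, we let $\Psi(x)=(\mathfrak a(x),\mathfrak c(x))$ be the parameters of the catenoid tangent to the meridian at $x$.

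\subsection{Admissible surfaces}\label{secadm}
Put $q=500$, and let $G$ be the group generated by the reflections in the vertical planes $\vartheta=0$ and $\vartheta=\pi/q$. \emph{Invariant} means $G$-invariant.

\begin{definition}
An \emph{admissible surface} is a finite disjoint union of connected, invariant, properly embedded minimal surfaces, each with finitely many ends. Every end is a graph $z=a\log r+b+O(r^{-1})$ over the exterior of a disc. The growth rates $a$ of all the ends are nonzero and distinct. Different components may intersect in $\R^3$.
\end{definition}

Let $\X$ be the Banach space of invariant $C^{2,1/2}_{\rm loc}$ functions which on each end are a multiple of $\log r$ plus $O(r^{-1})$. Let $\Y$ be the space of invariant $C^{0,1/2}_{\rm loc}$ functions which are $O(r^{-3})$. The remainders are measured in the usual scale-invariant H\"older norms. Let $L=\Delta+|A|^2$ be the Jacobi operator.

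On an end, $L$ differs from the flat Laplacian by $O(r^{-2})\nabla^2+O(r^{-3})\nabla+O(r^{-4})$. Separation of variables and a perturbation argument give, for large $R$,
\begin{equation}\label{endest}
\|u\|_{\X(r\ge2R)}\le C\big(\|Lu\|_\Y+\|u\|_{L^\infty(R\le r\le3R)}\big).
\end{equation}
Moreover $L:\X\to\Y$ is Fredholm of index zero. Indeed, by the theory of weighted spaces \cite{LM}, its index on invariant $O(r^{-1})$ functions is minus the number of ends, and each logarithm adds one. These facts use only the form of the ends. We call the surface \emph{nondegenerate} if $L:\X\to\Y$ is injective, hence invertible.

The invariant Jacobi fields of logarithmic growth on $\Cat(a,c)$ are spanned by $\tanh t$ and $1-t\tanh t$, where $t=(z-c)/a$. Since $|t|=\log(2r/a)+o(1)$, the catenoid is nondegenerate whenever $a\ne2/e$.

An end of an admissible surface is asymptotic to one half of a catenoid, whose parameters we call $\Psi_\infty$. The difference $v$ of the two height functions tends to zero and satisfies $\Delta_{\R^2}v=O(r^{-2}|\nabla^2v|+r^{-3}|\nabla v|)$. Decaying invariant harmonic functions are $O(r^{-q})$, so the decay of $v$ improves step by step to $|v|+r|\nabla v|\le Cr^{-460}$. The constant is locally uniform with respect to the end. Consequently:
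\begin{equation}\label{enddecay}
\text{if minimal ends converge in $\X$, then $r^{450}(\Psi-\Psi_\infty)$ converges uniformly.}
\end{equation}

\subsection{Scherk towers}
For $0<\omega<\pi/2$ the Scherk tower $S_\omega$ is the embedded minimal surface
$$
\cos^2\omega\,\cosh\frac{x_1}{\cos\omega}-\sin^2\omega\,\cosh\frac{x_2}{\sin\omega}=\cos x_3 .
$$
We recall its standard properties; see \cite[Section 2]{K97}. It is invariant under the translation $\tr$ by $2\pi$ along the $x_3$-axis and under the reflection $x_3\mapsto-x_3$. Its four \emph{wings} approach half-planes with directions $(\pm\cos\omega,\pm\sin\omega,0)$ at the rate $e^{-\rho}$, where $\rho$ is the linear coordinate in the direction of the wing. The Gauss map is a conformal diffeomorphism of $S_\omega/\tr$ onto the sphere minus four points of the equator, and it turns $L$ into a multiple of $\Delta_{\mathbb S^2}+2$. The component $\nu_3$ of the normal is a positive multiple of $\sin x_3$. So each \emph{slab} $l\pi\le x_3\le(l+1)\pi$ is mapped onto a hemisphere. Put
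$$
\kappa(\omega)=\int_{S_\omega/\tr}\nu_3^2>0 .
$$

Only a compact range of angles will occur at a time. Let $S=S_{\pi/4}$, with the function $y=x_3$. Choose a smooth family of diffeomorphisms $S\to S_\omega$ which commute with the two symmetries and preserve $(\rho,x_3)$ on the wings $\rho\ge\rho_0$. Extend $\rho$ to a symmetric function on $S$, with $0<\rho<\rho_0$ off the wings. Let $\chi_i$ be a cut-off on the $i$-th wing, equal to $1$ for $\rho\ge\rho_0+1$, and let $\chi_0=1-\sum_1^4\chi_i$. Let $\E$ be the space of smooth functions on $S/\tr$ all of whose derivatives are $O(e^{-\beta\rho})$ for every $\beta<1$.

A \emph{frame} is a triple $(v,n_1,n_2)$, where $n_1,n_2$ are independent unit vectors orthogonal to $v\ne0$. We put $n_3=-n_1$ and $n_4=-n_2$, and let $2\omega$ be the angle between $n_1$ and $n_2$. There is a similarity fixing $0$ which takes the third coordinate vector to $v$ and the wing directions of $S_\omega$ to the $n_i$. It gives a parametrized tower $P:S\to\R^3$, smooth in the frame, with
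\begin{equation}\label{P}
P=yv+Z,\qquad Z-\sum\chi_i\big(\rho|v|n_i+o_i\big)\in\E ,
\end{equation}
for certain vectors $o_i$. We denote by $\nu_i$ the limit of the normal on the $i$-th wing.

\begin{lemma}\label{cell}
Let $h\in\E$ satisfy $\int_{S/\tr}h\langle v,\nu\rangle=0$ on the tower $P$. Then $L\varphi=h$ has a solution with $\varphi-\sum\chi_i(a_i+b_i\rho)\in\E$ for some constants $a_i,b_i$. It can be chosen to depend linearly on $h$ and smoothly on the frame.
\end{lemma}

\begin{proof}
We have $L(\chi_i\rho)\in\E$, and Green's formula gives $\int\langle V,\nu\rangle L(\chi_i\rho)=2\pi\langle V,\nu_i\rangle$ for constant vectors $V$. The vectors $\nu_1,\nu_2$ span $v^\perp$. So after subtracting a combination of $L(\chi_1\rho)$ and $L(\chi_2\rho)$, we may assume that $h$ is orthogonal to every $\langle V,\nu\rangle$.

On the sphere the equation becomes $(\Delta+2)\varphi=2h/|A|^2$. The right side is in $L^p$ for all $p<2$ and is orthogonal to the kernel. There is a unique solution orthogonal to the kernel, and it is H\"older continuous with every exponent $\beta<1$. Since the distance to a puncture is comparable to $e^{-\rho}$, interior estimates on the wings give the stated form. We have inverted a smooth family of isomorphisms between weighted H\"older spaces, so the dependence on the frame is smooth.
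\end{proof}

\section{Desingularization along invariant curves}\label{secdes}

\begin{proposition}\label{desing}
Let $X:M\to\R^3$ be a nondegenerate admissible surface with connected image. Assume that its components meet transversally and never three at a point. Assume also that each double curve is invariant and crosses every meridian half-plane once, transversally. Let $\Gamma$ be the union of these curves. Then for all small $T$ with $1/T\in q\N$ there is a connected, nondegenerate admissible surface $M_T$, with the following properties as $T\to0$.
\begin{itemize}
\item[(i)] Away from $\Gamma$, $M_T$ converges to $M$ smoothly with multiplicity one. On the ends the differences of the height functions tend to zero in $\X$.
\item[(ii)] For $x_T\in\Gamma$, the surfaces $T^{-1}(M_T-x_T)$ subconverge smoothly, with multiplicity one, to a Scherk tower. Given $\eps>0$ there is $R$ such that, at distance at least $RT$ from $\Gamma$, $M_T$ is a graph over $M$ with gradient at most $\eps$ and with height $O(T)$ on compact sets.
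\end{itemize}
\end{proposition}

We write as if $\Gamma$ were connected; otherwise all its components are treated at once in the same way. In this section, constants may depend on $M$ but not on $T$. The mean curvature is defined by $\Delta X=H\nu$, so that its linearization is $L$.

\subsection{Approximate solutions}
Let $n_1,\dots,n_4$ be the conormals of the four half-sheets along $\Gamma$, and let $2\omega$ be the angle between $n_1$ and $n_2$. Parametrize $\Gamma$ by $\gamma(s)$, $s\in\R/2\pi\Z$, starting at $\vartheta=0$, in such a way that
\begin{equation}\label{speed}
|\gamma'|^2\kappa(\omega)\equiv J_0\quad\text{is constant.}
\end{equation}
Then $G$ acts by $s\mapsto\pm s+2\pi j/q$. Let $P_s$ be the tower of the frame $(\gamma',n_1,n_2)$ at $s$.

Cutting $M$ along $X^{-1}(\Gamma)$ gives a surface $M^\circ$ with four boundary collars. On them we use coordinates $(t,s)$, $0\le t\le t_0$, where $s$ is the foot point and $t|\gamma'(s)|$ is the distance to the boundary. The complement of $X(M)$ has a checkerboard colouring. We orient $M^\circ$ by the normal pointing to the black side, which is compatible with an orientation of the towers. Fix a cut-off $\zeta(t)$, equal to $1$ near $0$ and vanishing for $t\ge t_0/2$.

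We consider pairs $(W,E)$ of the following kind.
\begin{itemize}
\item $W=X+TU_1+T^2U_2+\cdots$ is a finite sum. The $U_j$ are vector fields along $M^\circ$, smooth up to the boundary. On the ends they have the form $w\mathbf e$ with $w\in\X$, and with the corresponding bounds on all derivatives.
\item $E(p,s,T)$ is a polynomial in $T$ whose coefficients are $\R^3$-valued elements of $\E$ depending smoothly on $s$.
\end{itemize}
Everything is equivariant, the reflections of $G$ acting on $p\in S/\tr$ by $y\mapsto-y$. Write $W_i$ for $W$ on the $i$-th collar, and set
$$
Y(p,s,T)=\chi_0\gamma(s)+\sum\chi_iW_i(T\rho,s,T)+T\zeta(T\rho)E(p,s,T),\qquad T\rho\le t_0 .
$$
The pair defines a map $X_T$. It is given by $p\mapsto Y(p,Ty(p),T)$ on the part $T\rho\le t_0$ of $S/\tr^{1/T}$, and by $W$ outside the collars, the two pieces being glued by $(t,s)=(T\rho,Ty)$. Its differential is $T\cdot DY$, where
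$$
DY=T^{-1}d_pY+Y_s\,dy
$$
is smooth up to $T=0$. We always require that
\begin{equation}\label{lead}
DY|_{T=0}=dP_s .
\end{equation}

Then $X_T$ is an immersion for small $T$. The rescaled metric $g=\langle DY,DY\rangle$, the normal $\nu$, the rescaled second fundamental form and the rescaled mean curvature $\hh=TH$ are smooth functions of $(p,s,T)$ up to $T=0$. They are computed from $DY$ by using $d_p+T\,dy\,\partial_s$ in place of $d$. On the wings each of them differs from the corresponding quantity for $W$, evaluated at $(T\rho,s)$, by an element of $\E$. Here and below, membership in $\E$ includes uniform bounds on all derivatives in $s$ and $T$. In particular
$$
\hh=T\sum\chi_iH[W_i](T\rho,s,T)+\hh^*,\qquad\hh^*\in\E,\qquad\psi:=\langle Y_s,\nu\rangle\in\E .
$$
The Taylor coefficients in $T$ of these elements of $\E$ can be computed at fixed $(p,s)$.

The tower can slide along $\Gamma$, and this gives a conservation law. Define a vector field $\mathsf b$ on $S/\tr$ by $DY(\mathsf b)=Y_s^\top$, and put
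$$
J(s,T)=\int_{S/\tr}\big(1-\mathsf b(y)\big)\,dA_g .
$$
The integrand is in $\E$, and $\mathsf b=\partial_y$ where $T\rho\ge t_0/2$. The first variation of the area element for the family $p\mapsto Y(p,Ty+\varsigma,T)$, $\varsigma\in\R$, reads
$$
T\partial_s\,dA_g=(d_p+T\,dy\wedge\partial_s)(\iota_{\mathsf b}dA_g)-\hh\psi\,dA_g .
$$
Now $dy\wedge\iota_{\mathsf b}dA_g=\mathsf b(y)\,dA_g$, and $\iota_{\partial_y}dA_g$ vanishes on the circles $\rho=\mathrm{const}$. Integration gives
\begin{equation}\label{noether}
\int_{S/\tr}\hh\psi\,dA_g=-T\,\partial_sJ .
\end{equation}
At $T=0$, $\mathsf b$ is the gradient of the harmonic function $\langle P_s,\gamma'\rangle$, which equals $|\gamma'|^2y$ on the wings. So $y$ may be replaced by $\langle P_s,\gamma'\rangle/|\gamma'|^2$ in the definition of $J$, and
\begin{equation}\label{J0}
J(s,0)=|\gamma'|^2\kappa(\omega).
\end{equation}

\begin{lemma}\label{formal}
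Let $f$ be a smooth invariant function with compact support in the interior of $M^\circ$. For every $k\ge1$ there is a pair $(W,E)$, depending smoothly on a real parameter $\mu$ and satisfying \eqref{lead}, such that
\begin{equation}\label{order}
H[W]=\mu Tf+O(T^k),\qquad\hh^*=O(T^k),\qquad\partial_sJ=O(T^k).
\end{equation}
These estimates hold with all derivatives, in $\Y$ on the ends for $H[W]$, and in $\E$ for $\hh^*$. For $\mu=0$ the pair does not depend on $f$.
\end{lemma}

\begin{proof}
For $k=1$ take $W_i=X+T\zeta(t)o_i(s)$, and take for $E$ the element of $\E$ in \eqref{P}. Then \eqref{order} follows from \eqref{speed} and \eqref{J0}. Assuming \eqref{order}, we remove the terms of order $T^k$ in three steps. The corrections solve linear equivariant problems, so we can make them equivariant by averaging over $G$.

\emph{Step 1: the tower.} Let $h$ be the coefficient of $T^k$ in $\hh^*$. Since $f$ vanishes near $t=0$ and $\psi\in\E$, \eqref{noether} and \eqref{order} give $\int h\langle\gamma',\nu\rangle=0$ on $P_s$, for every $s$. Solve $L\varphi=-h$ by Lemma \ref{cell}, and add to $W_i$ and $E$ the terms
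$$
T^k\zeta(t)(Ta_i+b_it)\nu_i,\qquad T^k\Big(\varphi\nu-\sum\chi_i(a_i+b_i\rho)\nu_i\Big).
$$
This adds $T^{k+1}\zeta(T\rho)\varphi\nu$ to $Y$, so now $\hh^*=O(T^{k+1})$. The other two estimates in \eqref{order} are preserved.

The remaining steps move the tower within the Scherk family. Suppose that we are given a vector field $U$ along $M^\circ$, and a variation of the frames $(v,n_1,n_2)=(\gamma',n_1,n_2)$, with derivative denoted by a dot. Suppose that on all four boundary circles
\begin{equation}\label{compat}
U_i(0,s)=V(s),\qquad V'=\dot v,\qquad\partial_tU_i(0,s)=(|v|n_i)^{\displaystyle\cdot}
\end{equation}
for one and the same $V$. Add $T^k(U+T\zeta(t)\dot o_i)$ to $W$, and add to $E$ the term
$$
T^{k-1}\chi_0V+T^k\Big(\dot Z-\sum\chi_i\big(\rho\,\partial_tU_i(0,s)+\dot o_i\big)\Big).
$$
At fixed $p$ this changes $Y$ by $T^kV+T^{k+1}\dot Z+O(T^{k+2})$. So it changes $DY$ by $T^kd\dot P$ and $Y_s$ by $T^k\dot v$, up to $O(T^{k+1})$. All the towers are minimal, and \eqref{J0} holds for every frame. Hence the coefficients of $T^k$ in $H[W]$, $\hh^*$ and $J$ change respectively by
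\begin{equation}\label{effect}
L\langle U,\nu\rangle,\qquad0,\qquad\big(|v|^2\kappa(\omega)\big)^{\displaystyle\cdot},
\end{equation}
and the lower coefficients do not change.

\emph{Step 2: the outer surface.} Let $h$ now be the coefficient of $T^k$ in $H[W]-\mu Tf$, referred to a smooth normal of $M$. It is smooth on $M^\circ$ up to the boundary. There is a solution of $Lu=-h$ which is $C^1$ on $M$, smooth on $M^\circ$ up to the boundary, and in $\X$ on the ends. To find it, first solve the equation to infinite order at $\partial M^\circ$ with zero Cauchy data, by Borel's lemma. The remaining error is smooth on $M$, and we apply nondegeneracy.

Since the two sheets are transverse, there is a unique $V(s)\perp\gamma'$ whose normal component on each sheet is $u$. Choose a $C^1$ field $U$ along $M$, smooth on $M^\circ$ and vertical on the ends, with normal component $u$ and equal to $V$ on $\Gamma$. Put $\dot v=V'$ and $\dot N_i=\partial_tU_i(0,s)$, so that $\dot N_{i+2}=-\dot N_i$. These vectors come from a variation of frames, with $N_i=|v|n_i$, exactly when
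$$
\langle\dot N_i,v\rangle=-\langle N_i,\dot v\rangle,\qquad\langle\dot N_i,N_i\rangle=\langle v,\dot v\rangle .
$$
These conditions concern only the tangential part of $\dot N_i$, and they agree for opposite half-sheets. We achieve them by adding to $U$ a tangent field that vanishes on $\Gamma$. Then \eqref{compat} holds, and by \eqref{effect} the correction gives $H[W]=\mu Tf+O(T^{k+1})$.

\emph{Step 3: the spacing of the handles.} For a periodic function $b(s)$, the tangent field $U=\zeta(t)(bX_s+tb'X_t)$ satisfies \eqref{compat} for the frames of the reparametrized curves $\gamma(s+\eps b(s))$. By \eqref{speed}, the changes \eqref{effect} are $0$, $0$ and $2J_0b'$. We choose $b$ so that the coefficient of $T^k$ in $J$ becomes constant.
\end{proof}

\subsection{The linearized equation}
Fix a large $k$. Let $\widetilde M_T$ be the surface given by Lemma \ref{formal} for $\mu=0$, and $L_T$ its Jacobi operator. Its mean curvature is $O(T^{k-1})$, and each derivative in the induced metric costs at most a factor $T^{-1}$. The surfaces $p\mapsto Y(p,Ty+\varsigma,T)$ satisfy the same estimate. Differentiating in $\varsigma$ gives
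\begin{equation}\label{slide}
L_T\psi=O(T^{k-2}).
\end{equation}

\begin{lemma}\label{tube}
Let $\delta>0$ be small and $\Omega=\{T\rho\le\delta\}\subset\widetilde M_T$. For small $T$, every invariant $u\in H^2(\Omega)\cap H^1_0(\Omega)$ satisfies $\|u\|_{2}\le C\|L_Tu\|_{2}$.
\end{lemma}

\begin{proof}
We use the metric $g$, which is the induced metric divided by $T^2$, and the form $Q(u)=\int(|\nabla u|^2-|A|^2u^2)$. The domain $\Omega$ consists of $2/T$ slabs $l\pi\le y\le(l+1)\pi$. The group $G$ permutes them freely, in $n=1/(qT)$ orbits. Among the invariant functions in $H^1_0(\Omega)$ we shall find a subspace of codimension at most $n$ on which $Q\ge C^{-1}T^2\|u\|_2^2$, and a subspace of dimension $n$ on which $Q\le-C^{-1}T^2\|u\|_2^2$. By min-max, no invariant eigenvalue then lies in $(-C^{-1}T^2,C^{-1}T^2)$. After rescaling, this is the lemma.

\emph{The positive subspace.} Let $Q_l$ be the form of the tower $P_s$, $s=(l+\frac12)\pi T$, on the $l$-th slab. On that slab
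\begin{equation}\label{freeze}
|Q(u)-Q_l(u)|\le C\int\Big(T(1+\rho)|\nabla u|^2+(Te^{-\rho/2}+T^2)u^2\Big).
\end{equation}
Extend $u$ by zero along the wings, and view it on the hemisphere through the Gauss map of $P_s$. We impose that it has mean zero there. This is one condition for each orbit.

The Neumann eigenvalues of the hemisphere begin with $0,2,2,6$. So $u=\langle V,\nu\rangle+w$, with a constant $V\perp\gamma'(s)$, where $w$ has Dirichlet energy $e_l$, has squared $L^2$ norm at most $e_l/6$ on the hemisphere, and
$$
Q_l(u)\ge\tfrac23e_l .
$$
By the trace inequality and integration along a wing, $\int_{\{\rho=\rho_1\}}w^2dy\le C(1+\rho_1)e_l$ for $\rho_1\ge\rho_0$. At $\rho=\delta/T$ we have $w=-\langle V,\nu\rangle$, and the vectors $\nu_i$ span $\gamma'(s)^\perp$. Hence $|V|^2\le C\delta T^{-1}e_l$. It follows that on the slab
$$
\int T(1+\rho)|\nabla u|^2\le C\delta e_l,\qquad\int e^{-\rho/2}u^2\le C\delta T^{-1}e_l,\qquad\int u^2\le C\delta^2T^{-2}e_l ,
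$$
with $C$ independent of $\delta$. For small $\delta$, \eqref{freeze} gives $Q(u)\ge\frac12\sum e_l\ge C^{-1}T^2\|u\|_2^2$.

\emph{The negative subspace.} Cut off $\psi$ so that it is supported in $\Omega$. This preserves \eqref{slide}, because $\psi\in\E$. The function $\psi$ is even under the rotations of $G$ and odd under its reflections. Consider sequences $(c_l)$ of period $2n$ with $c_{-1-l}=-c_l$. They form a space of dimension $n$. With $d_l=c_l-c_{l-1}$, the discrete Poincar\'e inequality gives $\sum d_l^2\ge C^{-1}T^2\sum c_l^2$.

Let $\theta_l(y)$ increase from $0$ to $1$ across $|y-l\pi|\le\eps$, symmetrically about $l\pi$. Let $\mathsf c(y)$ equal $c_{l-1}+d_l\theta_l$ near $y=l\pi$, and $c_l$ on the rest of the $l$-th slab. Let $\eta_l=\pm\eps_1\eta(\rho,y-l\pi)$, where $\eta\ge0$ is a fixed bump function on the first wing, even in its second variable, not identically zero on $y=l\pi$, and supported near that line. The sign is that of $\partial_y\psi$ on $y=l\pi$ at $T=0$.

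The function $u=\mathsf c\psi+\sum d_l\eta_l$ is invariant. Integration by parts and \eqref{slide} give
\begin{gather*}
Q(u)=\sum d_l^2q_l+O(T^{k-1})\sum c_l^2,\\
q_l=\int|\nabla\theta_l|^2\psi^2+2\int\langle\nabla\theta_l,\psi\nabla\eta_l-\eta_l\nabla\psi\rangle+Q(\eta_l).
\end{gather*}
As $T\to0$, the numbers $q_l$ approach, uniformly in $l$, their values on an exact tower. There $\psi=|\gamma'|\nu_3$ vanishes on $y=l\pi$ with nonzero normal derivative. As $\eps\to0$, the first term of $q_l$ tends to zero, and the second tends to $-2\int_{y=l\pi}|\eta_l||\nabla\psi|\le-C^{-1}\eps_1$. The third is $O(\eps_1^2)$. Choosing $\eps_1$, then $\eps$, then $T$ small, we get $q_l\le-C^{-1}$. Hence $Q(u)\le-C^{-1}T^2\sum c_l^2$, while $\|u\|_2^2\le C\sum c_l^2$.
\end{proof}

We define $\X$ and $\Y$ on $\widetilde M_T$ using the induced metric. The letter $\mathsf K$ denotes absolute constants, independent of $k$.

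\begin{lemma}\label{inverse}
If $k$ is large and $T$ is small, $L_T:\X\to\Y$ is invertible and $\|L_T^{-1}\|\le T^{-\mathsf K}$.
\end{lemma}

\begin{proof}
Since the index is zero, it is enough to prove the estimate. Let $\|u\|_{\rm out}$ be the $\X$-norm of $u$ on the complement of $\{T\rho<\delta/2\}$. Apply Lemma \ref{tube} to a cut-off of $u$, and then use Schauder estimates on balls of radius comparable to $T$. This gives
$$
\|u\|_{L^2(\Omega)}+T^{\mathsf K_0}\|u\|_\X\le C\big(\|u\|_{\rm out}+\|L_Tu\|_\Y\big)
$$
with an absolute $\mathsf K_0$. If the estimate fails for $\mathsf K=\mathsf K_0+1$, then along a sequence $T\to0$ there are functions $u_T$ with
$$
\|u_T\|_{\rm out}=1,\qquad\|u_T\|_{L^2(\Omega)}\le C,\qquad\|L_Tu_T\|_\Y\to0 .
$$

Take any $f$ as in Lemma \ref{formal}, and put $\varphi_T=T^{-1}\langle\partial_\mu X_T,\nu\rangle$ at $\mu=0$. This function is in $\X$ and is bounded by $C\log(2+r)$. Differentiating \eqref{order} in $\mu$ gives $L_T\varphi_T=f+O(T^{k-3}(1+r)^{-3})$. Green's formula has no boundary terms for two functions in $\X$, so
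$$
\int fu_T=\int\varphi_TL_Tu_T+o(1)\longrightarrow0 .
$$
Thus $u_T\to0$ weakly in the interior of $M^\circ$. There $L_T$ converges smoothly to $L$, so interior estimates give $u_T\to0$ in $C^{2,1/2}_{\rm loc}$. By \eqref{endest}, $\|u_T\|_{\rm out}\to0$, a contradiction.
\end{proof}

\subsection{The exact solution}
\begin{proof}[Proof of Proposition \ref{desing}]
Let $\xi_T$ be an equivariant field along $\widetilde M_T$ with $\langle\xi_T,\nu\rangle=1$, normal on $\{T\rho\le t_0\}$ and vertical on the ends. The map $u\mapsto H[X_T+u\xi_T]$ is smooth from a ball of radius $T^{\mathsf K}$ in $\X$ to $\Y$. Its value at $0$ is $O(T^{k-\mathsf K})$. Its derivative at $0$ is $L_T+O(T^{k-\mathsf K})$, and its second derivative is $O(T^{-\mathsf K})$.

By Lemma \ref{inverse} and the contraction principle, for large $k$ this map has a zero $u=O(T^{10})$ at which its derivative is invertible. This defines the minimal surface $M_T$. The derivative is the Jacobi operator of $M_T$ composed with multiplication by a positive function of the form $1+O(r^{-2})$. So $M_T$ is nondegenerate.

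Properties (i) and (ii) follow from the form of $Y$, from \eqref{lead} and from elliptic regularity. They imply that $M_T$ is embedded. Indeed, within distance $RT$ of $\Gamma$ it is close to an embedded tower at scale $T$. Beyond that distance it consists of graphs of height $O(T)$ over half-sheets which are at least $C^{-1}RT$ apart. The ends stay disjoint because their growth rates are distinct. Finally, $M_T$ is connected because $X(M)$ and the towers are connected.
\end{proof}

We next record how the Laplacian sees a tower. Fix an equivariant transverse field $\xi$ along $M$, vertical on the ends. By (ii), $M_T$ is parametrized away from $\Gamma$ by a map $\Phi=X+w_T\xi$. Given a double curve $\Gamma$ and a small $\delta$, let $\mathcal A\subset M$ be the two \emph{annuli} of points at distance at most $2\delta$ from its preimage. The \emph{inner annuli} are those at distance less than $\delta$. The \emph{node} $\Nd$ is the part of $M_T$ near $\Gamma$ bounded by $\Phi(\partial\mathcal A)$.

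\begin{lemma}\label{node}
If $\delta$ is small, and then $T$ is small, every Lipschitz function $u$ on $\Nd$ determines a Lipschitz function $u^\flat$ on $\mathcal A$ with the following properties. It equals $u\circ\Phi$ off the inner annuli, its two restrictions to $\Gamma$ agree, and, with an absolute constant $C_0$,
\begin{gather*}
\int_{\mathcal A}(u^\flat)^2\le C_0\int_\Nd u^2,\qquad\int_{\mathcal A}|\nabla u^\flat|^2\le C_0\int_\Nd|\nabla u|^2,\\
\int_\Nd u^2\le C_0\int_{\mathcal A}(u^\flat)^2+C_0\delta^2\int_\Nd|\nabla u|^2 .
\end{gather*}
Moreover, $\Nd$ has area at most $C_0\delta\,\mathrm{length}(\Gamma)$.
\end{lemma}

\begin{proof}
For small $\delta$, each of the four half-annuli is nearly isometric to $[0,2\delta]\times\Gamma$, with first coordinate the distance $d$. For large $R$, $\Phi$ is nearly isometric on $RT\le d\le2\delta$. Let $u_i=u\circ\Phi$ on the $i$-th of these pieces, and put $\mathsf D=\int_\Nd|\nabla u|^2$.

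Divide $\Gamma$ into arcs of length about $T$. By (ii), the rest of $\Nd$ is covered, with bounded overlap, by connected domains of size $T$, one for each arc. We may take each to contain the four curves $\Phi(\{d=RT\})$ over its arc, and to be uniformly bi-Lipschitz to a fixed smooth domain after rescaling. Let $\bar u$ be the step function on $\Gamma$ given by the means of $u$ on these domains.

The Poincar\'e and trace inequalities give $\int_\Gamma|u_i(RT,\cdot)-\bar u|^2\le CT\mathsf D$. They also bound the integral of $u^2$ over the domains by $CT\int_\Gamma\bar u^2+CT^2\mathsf D$. Integrating in $d$ and taking $T$ small, we get, with an absolute $C_1$,
$$
\int_\Gamma|u_i(d,\cdot)-\bar u|^2\le C_1\delta\mathsf D\quad(RT\le d\le2\delta),\qquad\int_\Nd u^2\le C_1\delta\int_\Gamma\bar u^2+C_1\delta^2\mathsf D .
$$
For $d\le\delta$ define, on the $i$-th half-annulus,
$$
u^\flat(d,\cdot)=\frac d\delta\,u_i(2\delta-d,\cdot)+\Big(1-\frac d\delta\Big)u_1(2\delta-d,\cdot).
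$$
The three inequalities follow from the last two estimates. The area bound is the case $u=1$.
\end{proof}

\section{An infinite net of catenoids}\label{secnet}

From now on $C$ denotes absolute constants.

\subsection{The parameters}
Let $d(a,c)$ be the distance from $\Cat(a,c)$ to the origin. If $d(a,c)\le R$, then $a\le R$ and $|c|\le2R$. Fix a large integer $n_0$. For each $n\ge n_0$ choose a maximal $n^{-10}$-separated subset of
$$
\{(a,c):\ a\ge n^{-4},\ n\le d(a,c)<n+1\}.
$$
It has $O(n^{22})$ points. The open square of half-side $n^{-10}$ about such a point is a \emph{regular box}. Its \emph{level} is the value of $d$ at its centre.

For Theorem \ref{thm2} we also use \emph{special boxes}. We are given numbers $w_k>0$, and integers $R_k\ge2R_{k-1}$ which are very large in terms of $n_0$, $k$ and $w_k$. The $k$-th special box has centre $(R_k^{-3},R_k)$ and half-side $R_k^{-10}$. We assign to it the level
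$$
\big(R_k^2+(w_k+1/R_k)^2\big)^{1/2}<R_k+1 .
$$
For Theorem \ref{thm1} there are no special boxes.

List all the boxes as $U_1,U_2,\dots$ in order of nondecreasing level $d_j$, and let $\eta_j$ be the half-side of $U_j$. We say that a catenoid is \emph{in} $U_j$ if its parameters are. The map $x\mapsto c'\mathbf e+(a'/a)(x-c\mathbf e)$ takes $\Cat(a,c)$ to $\Cat(a',c')$. If the parameters differ by $O(R^{-10})$, $a\ge R^{-4}/2$ and $|c|\le3R$, it moves the points of $B_{3R}$ by $O(R^{-5})$. So a catenoid in a regular box $U_j$ has distance $d_j+O(d_j^{-5})$ from the origin. A catenoid in a special box has distance at least $d_j-2$. Since $j\le Cd_j^{23}$, we obtain
\begin{equation}\label{poly}
|x|\ge2\quad\text{and}\quad|x|^{40}\ge j/\eta_j\qquad\text{for all $x$ on a catenoid in $U_j$.}
\end{equation}

\begin{lemma}\label{separate}
Let $x,x'\in\Pi$ and $R=|x'|\ge|x|$. Assume that $R-R^{-3}\ge n_0$, $|x-x'|\ge1/R$ and $r(x')\ge1/R$. There is a regular box $U_l$ with $R-R^{-3}<d_l<R$ such that $x$ and $x'$ lie on opposite sides of every catenoid in $U_l$, at distance at least $R^{-3}/8$ from it.
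\end{lemma}

\begin{proof}
Let $\upsilon=x'/R$ and $t=R^{-3}/4$. Consider the catenoid whose meridian is tangent at $(R-t)\upsilon$ to the circle of radius $R-t$ about the origin. It has $a=(R-t)r(x')^2/R^2\ge2t$. The convex region bounded by this meridian lies in the half-plane $\langle\cdot,\upsilon\rangle\ge R-t$, so the catenoid has distance $R-t$ from the origin. The region contains the disc of radius $t$ about $x'$, because the curvature of the meridian is at most $1/a$. On the other hand,
$$
\langle x,\upsilon\rangle\le R-|x-x'|^2/(2R)\le R-2t .
$$
So this catenoid separates the two points with margin $t$. Its parameters are within $O(R^{-10})$ of the centre of a regular box, and that box has the required properties.
\end{proof}

\subsection{The inductive construction}
We construct connected, nondegenerate admissible surfaces $M_1,M_2,\dots$, starting from $M_0=\emptyset$. At stage $l$ we add to $M_{l-1}$ a \emph{bundle} of $N_l$ catenoids in $U_l$, and we apply Proposition \ref{desing} and Lemma \ref{node}. The catenoids used are numbered consecutively as $\Cat_\alpha$ and are called \emph{sheets}.

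We keep track of them by smooth equivariant maps $F^l_\alpha:\Cat_\alpha\to\R^3$ which preserve $\vartheta$. Each node \emph{joins} two sheets, and it determines in each of them an annulus, an inner annulus and a \emph{central curve}. The map $F_\alpha^l$ embeds the complement of the inner annuli into $M_l$. The images of the components of the complement of the annuli are the \emph{edges}. The surface $M_l$ is the union of its edges and nodes, which have disjoint interiors.

These data are updated as follows. For a sheet added at stage $l$, let $F^{l-1}_\alpha$ be the inclusion. The new annuli and central curves are the preimages of $\mathcal A$ and $\Gamma$ under the maps $F_\alpha^{l-1}$. We choose $\xi$ tangent to the meridian half-planes on the images of the complements of the old inner annuli. We put $F^l_\alpha=\Phi\circ F^{l-1}_\alpha$ off the inner annuli, and we extend the displacement over them by a cut-off. The old nodes are carried along by $\Phi$.

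Let $\epsilon_0$ be a small absolute constant, and put $\epsilon_\alpha=(2^{-\alpha}\epsilon_0)^{16}$. We maintain three conditions.
\begin{itemize}
\item[(A)] In the norm $\|F\|=\sup(|F|/r+|dF|)$ we have $\|F_\alpha^l-F_\alpha^{l-1}\|\le2^{-l}\eta_l'$. Here $\eta'_l\le\eta_l$ is a decreasing sequence, whose $l$-th term may be chosen as small as we like at stage $l$.
\item[(B)] The map $\Psi$ is defined on the edges. Let $\Psi_\alpha^\pm=(\mathfrak a_\alpha^\pm,\mathfrak c^\pm_\alpha)$ be the values of $\Psi_\infty$ at the two ends of $M_l$ that come from $\Cat_\alpha$. On the points of the edges that come from the corresponding half of $\Cat_\alpha$,
$$
\sup|x|^{450}|\Psi(x)-\Psi_\alpha^\pm|<\epsilon_\alpha .
$$
\item[(C)] The nodes created at stage $i$, and the images of their annuli, lie in a fixed open set $\B_i$. This set is obtained by revolving finitely many discs, with centres $x_k\in\Pi$, $|x_k|\ge2$, and radii $\varrho_k$, such that
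\begin{equation}\label{content}
\sum|x_k|^{41}\varrho_k^{1/2}<\epsilon_0^{1/2}.
\end{equation}
\end{itemize}
Conditions (B) and (C) say that the surface is so close to being rotational that there is room to add more catenoids without creating triple points.

\begin{lemma}\label{guide}
If $M_{l-1}$ satisfies (B) and (C), there is a catenoid $\Cat^l=\Cat(a_l,c_l)$ in $U_l$, with $a_l\ne2/e$, that has the following properties.
\begin{itemize}
\item[(i)] It avoids $\overline\B_i$ for all $i<l$, and its waist avoids $M_{l-1}$.
\item[(ii)] Its growth rates differ from those of $M_{l-1}$, and its meridians are transverse to those of $M_{l-1}$.
\item[(iii)] The set $\pr(\Cat^l\cap M_{l-1})$ is covered by finitely many open discs satisfying \eqref{content}.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\sum\epsilon_\alpha^{1/4}$ is small, we can choose $a_l\ne2/e$ in the range of $U_l$ with $|a_l-\mathfrak a_\alpha^\pm|\ge\epsilon_\alpha^{1/4}\eta_l$ for all the earlier sheets. Then $c_l$ ranges over an interval of length $2\eta_l$.

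By \eqref{holder}, the values of $c$ for which $\Cat(a_l,c)$ meets one of the closed discs of (C) have measure at most $C(|x_k|\varrho_k)^{1/2}$. By \eqref{poly}, only discs with $|x_k|^{40}\ge C^{-1}l/\eta_l$ matter. So the sets $\overline\B_i$, $i<l$, together exclude values of measure at most $C\epsilon_0^{1/2}\eta_l$.

Suppose that the waist of $\Cat(a_l,c)$ meets an edge of $\Cat_\alpha$ at $x$. Then $c=\mathfrak c(x)\pm\zz_{\mathfrak a(x)}(a_l)$. By (B), \eqref{holder} and \eqref{poly}, $c$ is within $C\epsilon_\alpha^{1/2}\eta_l$ of one of four numbers that depend only on $\alpha$. Hence for small $\epsilon_0$ we can choose $c_l$ so that (i) holds.

Any $x\in\Cat^l\cap M_{l-1}$ now lies on an edge of some $\Cat_\alpha$. By (B) and \eqref{poly},
\begin{equation}\label{angle}
|\mathfrak a(x)-a_l|\ge\tfrac12\epsilon_\alpha^{1/4}\eta_l\ge\tfrac12\epsilon_\alpha^{1/4}|x|^{-40}.
\end{equation}
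This proves (ii), and (ii) implies that the intersection is compact.

For (iii), sort the points $x$ of the intersection by the sheet $\alpha$, by its half, by the signs of $z-\mathfrak c(x)$ and $z-c_l$, and by the power $R$ of $2$ with $R\le|x|<2R$. Let $x,x'$ be in the same class, with radii $r\le r'$. With the appropriate signs, the function
$$
\big(\mathfrak c(x)\pm\zz_{\mathfrak a(x)}\big)-\big(c_l\pm\zz_{a_l}\big)
$$
vanishes at $r$. By (B) and \eqref{holder}, its absolute value at $r'$ is at most $C\epsilon_\alpha^{1/2}R^{-224}$. By \eqref{holder} and \eqref{angle}, its derivative has absolute value at least $C^{-1}\epsilon_\alpha^{1/4}R^{-41}$ on $(r,r')$. So $r'-r\le C\epsilon_\alpha^{1/4}R^{-183}$.

By \eqref{holder} again, the class projects into a disc of radius $C\epsilon_\alpha^{1/8}R^{-91}$. This disc contributes at most $C\epsilon_\alpha^{1/16}R^{-4}$ to \eqref{content}. The sum over all the classes is at most $C\epsilon_0<\epsilon_0^{1/2}$.
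\end{proof}

We call $\Cat^l$ the \emph{guide} of stage $l$. By (ii), $\Cat^l\cap M_{l-1}$ consists of finitely many embedded closed curves transverse to the meridian half-planes. Each is therefore a graph over $\vartheta$. Each meets both mirrors of $G$, so it is invariant.

Now let $N_l$ be any positive integer. It will be specified later, in terms of $M_{l-1}$ and $\Cat^l$. The bundle consists of the catenoids
$$
\Cat(a_l+\eps^2i,\ c_l+\eps i),\qquad i=1,\dots,N_l ,
$$
whose heights we perturb by $o(\eps)$ so that no three of them meet. Taking $\eps$ small will be called \emph{making the bundle thin}. Then each member is nondegenerate, avoids the sets $\overline\B_i$, $i<l$, and meets $M_{l-1}$ in curves close to those of the guide.

The circles in which two members meet avoid $M_{l-1}$. Indeed, the difference of the radii of members $i$ and $i'$ at height $z$, divided by $\eps(i-i')$, converges locally uniformly to $-\sinh((z-c_l)/a_l)$. This vanishes only at the waist. We define $\B_l$ by the discs of Lemma \ref{guide}(iii), together with very small discs about these circles.

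The union of $M_{l-1}$ and the bundle is connected, since two proper minimal surfaces in $\R^3$ intersect unless they are parallel planes \cite{HM}. So Proposition \ref{desing} applies. Choose $\delta$ so small that the new annuli are disjoint from each other and from the old ones, lie in $\B_l$, and satisfy $\delta\le\eta_l$ and $\delta|x|\le1$. We also require the new annuli and nodes to have total area at most $1$. Finally, choose $T$ small. By Proposition \ref{desing}(i) and \eqref{enddecay}, conditions (A), (B) and (C) hold for $M_l$.

By construction, if $\Cat_\beta$ is in bundle $l$ and $\Cat_\alpha$ is in an earlier bundle, then
\begin{equation}\label{central}
\text{the nodes joining $\Cat_\alpha$ and $\Cat_\beta$ correspond to the curves of $F_\alpha^{l-1}(\Cat_\alpha)\cap\Cat_\beta$.}
\end{equation}

\subsection{The limit surface}
By \eqref{poly}, only finitely many bundles meet a given ball. At all later stages $M_l$ is, in that ball, a graph over $M_{l-1}$, as small as we wish in $C^l$. By (A), no distant part of the surface drifts into the ball. So, if $T$ is small enough at each stage, the surfaces $M_l$ converge smoothly with multiplicity one to a properly embedded minimal surface $M$. We also take $T$ so small that (C) holds in the limit and that each node changes in total by a nearly isometric map.

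The maps $F^l_\alpha$ converge to maps $F_\alpha$, with
\begin{equation}\label{drift}
\|F_\alpha-F_\alpha^{l-1}\|\le\eta_l'\le\eta_l
\end{equation}
whenever $F_\alpha^{l-1}$ is defined. The surface $M$ is the union of its edges and nodes. It is connected, because the nodes connect the edges of each sheet, and every sheet after the first is joined to an earlier one.

For $u\in C^\infty_c(M)$ put $\|u\|_{H^1}^2=\int_M(u^2+|\nabla u|^2)$. Define a compactly supported Lipschitz function $u_\alpha$ on $\Cat_\alpha$ by $u\circ F_\alpha$ off the annuli, and by $u^\flat$ on them. If a node joins $\Cat_\alpha$ and $\Cat_\beta$, then $u_\alpha$ and $u_\beta$ agree at the points of its two central curves that have the same $\vartheta$. By \eqref{content}, $|x|$ varies by at most a factor $2$ on each node. Lemma \ref{node} therefore gives
\begin{gather}
\sum_\alpha\int_{\Cat_\alpha}\big(u_\alpha^2+|\nabla u_\alpha|^2\big)\le C\|u\|_{H^1}^2,\label{N1}\\
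\int_M|x|^{2\theta}u^2\le C\sum_\alpha\int_{\Cat_\alpha}|x|^{2\theta}u_\alpha^2+C\int_M|x|^{2\theta-2}|\nabla u|^2\qquad(\theta=0,1).\label{N2}
\end{gather}

\section{Proof of Theorem \ref{thm1}}\label{sec1}

We allow special boxes in this section, since the estimates will be used again. We first show that every sheet is finely cut by later bundles.

\begin{lemma}\label{cut}
There is an absolute constant $L_0\ge1$ with the following property. Let $\Cat_\alpha$ be in bundle $j$, and let $I$ be an arc of a meridian of $\Cat_\alpha$ of length $L_0/R$, where $R=\min_I|x|$. If $U_j$ is the $k$-th special box, assume that $r\ge w_k+2/R_k$ on $I$. Then there is a regular bundle $l>j$ such that, for each of its sheets $\Cat_\beta$, the arc $I$ meets the central curve of a node joining $\Cat_\alpha$ and $\Cat_\beta$.
\end{lemma}

\begin{proof}
Let $x_0$ be the point of the meridian nearest to the origin. The points of $I$ with $r\le10/R$ or $|x-x_0|\le10/R$ lie in a bounded number of arcs of length $C/R$. So if $L_0$ is large, $I$ contains an arc of length $10/R$ which avoids them and lies in one half of the meridian. Its endpoints $x,x'$ satisfy $|x-x'|\ge7/R$.

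We claim that
\begin{equation}\label{beyond}
|F_\alpha(x)|,\ |F_\alpha(x')|\ge d_j+10R^{-3}.
\end{equation}
This is clear from \eqref{drift} if $R\ge2d_j$. Otherwise $F_\alpha$ moves the two points by $O(R^{-9})$, and there are two cases.

If $U_j$ is regular, convexity gives $|x|^2\ge|x_0|^2+|x-x_0|^2$. Hence $|x|\ge|x_0|+30R^{-3}$, while $|x_0|=d_j+O(R^{-5})$.

If $U_j$ is special and $\Cat_\alpha=\Cat(a,c)$, then $|x|^2\ge r^2+(c-\zz_a(r))^2$. The right side increases for $r\ge w_k$. At $r=w_k+2/R_k$ it is at least $d_j^2+w_k/R_k$, because $c\,\zz_a(r)=O(R_k^{-2}\log R_k)$ there. So $|x|\ge d_j+w_k/(3R_k^2)$, which is enough since $R_k$ is large. The same estimates hold for $x'$, and the claim follows.

By \eqref{drift}, Lemma \ref{separate} applies to $F_\alpha(x)$ and $F_\alpha(x')$, in a suitable order. It gives a regular box $U_l$, and $d_l>d_j$ by \eqref{beyond}, so $l>j$. By \eqref{drift}, the points $F_\alpha^{l-1}(x)$ and $F_\alpha^{l-1}(x')$ are within $O(R^{-9})$ of the previous two. So they also lie on opposite sides of $\Cat_\beta$. Hence $F_\alpha^{l-1}(I)$ meets $\Cat_\beta$, and \eqref{central} concludes the proof.
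\end{proof}

We now fix the multiplicities. We take $N_1=1$, and for $l>1$ we require
\begin{equation}\label{mult}
N_l\ge a_l^{-1}\cdot\#\{\text{curves of }\Cat^l\cap M_{l-1}\}\cdot\max_{\Cat^l\cap M_{l-1}}|x|^2 .
\end{equation}
If $\Cat_\alpha$ is in the $k$-th special bundle, put $D_\alpha=\Cat_\alpha\cap\{r\le w_k-4L_0/R_k\}$. Otherwise put $D_\alpha=\emptyset$.

\begin{proposition}\label{hardy}
For all $u\in C^\infty_c(M)$,
$$
\sum_\alpha\int_{\Cat_\alpha\setminus D_\alpha}|x|^2u_\alpha^2\le C\|u\|_{H^1}^2 .
$$
\end{proposition}

\begin{proof}
Let $I$ be an arc of a meridian of a catenoid, of length $|I|$, and let $\ell_*$ be its point nearest to the waist. Then $(r(\ell-\ell_*))'\ge r$ on $I$. Integration by parts gives, for Lipschitz $v$,
\begin{equation}\label{poinc}
\int_Iv^2r\,d\ell\le2|I|\sum_{\partial I}rv^2+4|I|^2\int_I(v')^2r\,d\ell .
\end{equation}
If $r$ varies by at most a factor $2$ on $I$, the same inequality holds with only one endpoint in the sum and with larger constants.

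Fix $\vartheta$, and let $E_\alpha(\vartheta)=\int(u_\alpha^2+(\partial_\ell u_\alpha)^2)\,r\,d\ell$ along the meridian of $\Cat_\alpha$ at that angle. In each regular bundle $l$ select a sheet $\Cat_{\beta(l)}$ for which $E_\beta(\vartheta)$ is least. On the meridians of all the sheets of earlier bundles, mark the points of the central curves of the nodes that join them to $\Cat_{\beta(l)}$. At such a point $u_\alpha$ equals a value of $u_{\beta(l)}$. Since $r\ge a_l/2$ on $\Cat_{\beta(l)}$, the one-dimensional Sobolev inequality gives
$$
u_\alpha^2\le\frac{C}{a_l}E_{\beta(l)}(\vartheta)\le\frac{C}{a_lN_l}\sum_{\beta\text{ in bundle }l}E_\beta(\vartheta).
$$
Bundle $l$ produces one marked point for each curve of $\Cat^l\cap M_{l-1}$. So \eqref{mult} gives
\begin{equation}\label{traces}
\sum_{\text{marked points}}|x|\,r\,u_\alpha^2\le C\sum_\beta E_\beta(\vartheta).
\end{equation}

By Lemma \ref{cut}, the marked points divide the meridian of $\Cat_\alpha\setminus D_\alpha$ into arcs $I$ with $|I|\le C/\max_I|x|$. Both ends of each arc are marked, except for the arcs adjacent to $D_\alpha$. These have one marked end, and $r$ is nearly constant on them. Multiply \eqref{poinc} by $\max_I|x|^2$, sum over the arcs and the sheets, and use \eqref{traces}. This gives
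$$
\sum_\alpha\int_{\text{meridian of }\Cat_\alpha\setminus D_\alpha}|x|^2u_\alpha^2\,r\,d\ell\le C\sum_\alpha E_\alpha(\vartheta).
$$
Now integrate in $\vartheta$ and use \eqref{N1}.
\end{proof}

If there are no special boxes, Proposition \ref{hardy} and \eqref{N2} with $\theta=1$ give \eqref{main}. Since $M$ is proper, Rellich's theorem and \eqref{main} show that the embedding $H^1(M)\subset L^2(M)$ is compact. So the spectrum is discrete. As $M$ is connected and has infinite area, $0$ is not an eigenvalue. This proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec2}

The case $K=\emptyset$ is Theorem \ref{thm1}. Otherwise choose a sequence $t_k$ which is dense in $K$ and takes each of its values infinitely often. Put $w_k=t_k^{-1/2}$. Note that $K\D$ is closed, because $\min K>0$. We write $(\cdot,\cdot)$ for the product in $L^2(M)$.

\subsection{The cells}
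For a catenoid $\Cat$ in the $k$-th special box let $D=\Cat\cap\{r\le w_k\}$. As $R_k\to\infty$, and after a vertical translation, $D$ converges smoothly away from the axis to two discs of radius $w_k$. Its Dirichlet eigenvalues converge to those of the two discs. This follows from min-max, for two reasons. Points have zero capacity. Also, by the Michael--Simon inequality \cite{MS}, functions bounded in $H^1_0(D)$ are uniformly bounded in $L^4$, so no mass concentrates in the neck.

Let $f_i$ be orthonormal Dirichlet eigenfunctions of $D$, corresponding to all the eigenvalues $\lambda_{k,i}\le2^k$. For large $R_k$ there are at most $n_k$ of them, and $|\nabla f_i|\le C_k$ where $r\ge w_k/2$. Here $n_k\ge1$ and $C_k$ depend only on $k$ and $w_k$. Moreover,
\begin{equation}\label{eig}
\begin{gathered}
\text{each $\lambda_{k,i}$ is within $1/k$ of $t_k\D$, and}\\
\text{each point of $t_k\D\cap[0,2^k-1]$ is within $1/k$ of some $\lambda_{k,i}$.}
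\end{gathered}
\end{equation}

Let $\zeta(r)$ be a cut-off, equal to $1$ for $r\le w_k-2/R_k$ and to $0$ for $r\ge w_k-1/R_k$, with the natural bounds on its derivatives. Put $g_i=\zeta f_i$. Then $(\Delta+\lambda_{k,i})g_i$ is supported in the layer $\Lambda=D\cap\{r\ge w_k-3L_0/R_k\}$. After enlarging $C_k$,
\begin{equation}\label{layer}
\|(\Delta+\lambda_{k,i})g_i\|_2\le C_kR_k^{1/2},\qquad\|g_i-f_i\|_2\le C_kR_k^{-1/2}.
\end{equation}
Put $\eps_k=2^{-k}/n_k$. We fix $R_k\ge2^k$ so large that all this holds for every catenoid in the box, and that $C_kR_k^{-1/2}$ is less than a small absolute multiple of $\eps_k$. This completes the list of boxes.

\begin{lemma}\label{modes}
Let $U_j$ be the $k$-th special box, and take for $\Cat$ the guide $\Cat^j$. Choose $N_j$ large, then make the bundle thin, and then choose $\eta_j'$ small. There are functions $\phi_{k,i}\in C_c^\infty(M)$, supported where $||x|-R_k|<2$, such that for all $u\in C_c^\infty(M)$:
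\begin{itemize}
\item[(a)] $|(\phi_{k,i},\phi_{k,i'})-\delta_{ii'}|\le\eps_k$;
\item[(b)] $|(u,(\Delta+\lambda_{k,i})\phi_{k,i})|\le\eps_k\|u\|_{H^1}$;
\item[(c)] $\displaystyle\sum_{\beta\text{ in bundle }j}\int_{D_\beta}u_\beta^2\le C\sum_i(u,\phi_{k,i})^2+C2^{-k}\|u\|_{H^1}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $N=N_j$, $R=R_k$ and $w=w_k$. The indices $\beta,\beta'$ run over bundle $j$. We identify each $\Cat_\beta$ with the guide by a similarity, which is close to the identity when the bundle is thin. Then $D_\beta\subset D\setminus\Lambda$, and $\Lambda$ is disjoint from $D_\beta'$, the set $D_\beta$ taken on any member of the bundle.

The definition of $d_j$ shows that $|x|\le d_j-w/(2R^2)$ on $D$. Extend each $g_i$ to a function $\tilde g_i\in C^\infty_c(\R^3)$, supported in a thin tubular neighbourhood of $D$ inside the ball of radius $d_j-w/(4R^2)$. These extensions are fixed before $N$ is chosen. The edges and nodes created after stage $j$ stay outside that ball, because regular catenoids of later stages have distance at least $d_j-O(R^{-5})$ from the origin. Put
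$$
\phi_{k,i}=N^{-1/2}\tilde g_i|_M,\qquad v=N^{-1/2}\sum_\beta u_\beta|_D .
$$

On a minimal surface, $\Delta\tilde g_i$ is the trace of the ambient Hessian over the tangent plane. So it is bounded independently of $N$. On the edges of bundle $j$ it is uniformly close to $\Delta g_i$, by \eqref{drift}. The rest of $M$ inside the supports consists of earlier edges and of nodes. Its area, and the total area of the annuli in the sets $D\subset\Cat_\beta$, are bounded independently of $N$. By Cauchy--Schwarz and \eqref{N1},
\begin{equation}\label{transfer}
\begin{gathered}
(\phi_{k,i},\phi_{k,i'})=\int_Dg_ig_{i'}+o(1),\qquad(u,\phi_{k,i})=\int_Dvg_i+o(1)\|u\|_{H^1},\\
(u,\Delta\phi_{k,i})=\int_Dv\,\Delta g_i+o(1)\|u\|_{H^1}.
\end{gathered}
\end{equation}
Here $o(1)$ is independent of $u$ and can be made as small as we wish by the stated choices. By \eqref{N1} and Proposition \ref{hardy},
\begin{equation}\label{vbounds}
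\|v\|_{H^1(D)}\le C\|u\|_{H^1},\qquad\|v\|_{L^2(\Lambda)}\le CR^{-1}\|u\|_{H^1}.
\end{equation}
Now (a) and (b) follow from \eqref{layer}, \eqref{transfer} and \eqref{vbounds}.

For (c), note that $\zeta v\in H^1_0(D)$ and that $\|\nabla(\zeta v)\|_2\le C\|u\|_{H^1}$ by \eqref{vbounds}. Also $\int\zeta vf_i=\int vg_i$. Expanding in eigenfunctions and using \eqref{transfer}, we get
\begin{equation}\label{mean}
\int_{D\setminus\Lambda}v^2\le\int_D(\zeta v)^2\le2\sum_i(u,\phi_{k,i})^2+C2^{-k}\|u\|_{H^1}^2 .
\end{equation}
Since
$$
\sum_\beta u_\beta^2=v^2+\frac1{2N}\sum_{\beta,\beta'}(u_\beta-u_{\beta'})^2,
$$
it remains to show that the functions $u_\beta$ are close to one another. They are tied together by the earlier sheets, as we now check.

As in the proof of Lemma \ref{cut}, every arc of length $2L_0/R$ in a meridian of $D$ contains two points to which Lemma \ref{separate} applies. The resulting box has level less than $d_j$, so it belongs to an earlier stage. Let $\Cat_\alpha$ be a sheet of that stage. By (A), the straight homotopy from its meridian to the meridian of $F_\alpha^{j-1}(\Cat_\alpha)$ is proper and avoids the two points. So the arc meets $F_\alpha^{j-1}(\Cat_\alpha)$, and hence, by Lemma \ref{guide}(i), it meets $M_{j-1}$. Thus each meridian of $D\setminus\Lambda$ is covered by consecutive arcs of length at most $C/R$, contained in $D$, whose ends lie on $\Cat^j\cap M_{j-1}$.

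Consider one such end, lying on an edge of $\Cat_\alpha$. By \eqref{central}, near it $\Cat_\alpha$ is joined to both $\Cat_\beta$ and $\Cat_{\beta'}$. As the bundle becomes thin, the corresponding points of the central curves approach each other on $\Cat_\alpha$, and they approach the given end on $\Cat_\beta$ and on $\Cat_{\beta'}$. Integrating along the three meridians, we find that at this end
$$
(u_\beta-u_{\beta'})^2\le o(1)\big(E_\alpha(\vartheta)+E_\beta(\vartheta)+E_{\beta'}(\vartheta)\big),
$$
where $o(1)\to0$ as the bundle becomes thin with $N$ fixed. The number of ends does not depend on the bundle. Apply \eqref{poinc} to $u_\beta-u_{\beta'}$, integrate in $\vartheta$, and sum over $\beta$ and $\beta'$. By \eqref{N1},
$$
\frac1{2N}\sum_{\beta,\beta'}\int_{D\setminus\Lambda}(u_\beta-u_{\beta'})^2\le\big(CR^{-2}+N\,o(1)\big)\|u\|_{H^1}^2 .
$$
Together with \eqref{mean}, this proves (c).
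\end{proof}

\subsection{The essential spectrum}
Let $M$ be constructed with \eqref{mult} at every stage, and with the choices of Lemma \ref{modes} at the special stages. The functions $\phi_{k,i}$ with different $k$ have disjoint supports. By (a), Bessel's inequality holds for the whole family with constant $2$.

Let $\lambda\in t\D$, where $t$ is one of the values $t_k$. By \eqref{eig} there is an infinite subfamily of the $\phi_{k,i}$, with distinct $k$, along which $\lambda_{k,i}\to\lambda$. These functions are orthogonal, their norms tend to $1$, and by (b)
$$
\big\|(1-\Delta)^{-1/2}(\Delta+\lambda)\phi_{k,i}\big\|_2\to0 .
$$
The function $s\mapsto|\lambda-s|/\sqrt{1+s}$ is bounded away from zero outside any neighbourhood of $\lambda$ in $[0,\infty)$. So the spectral projection of every such neighbourhood has infinite rank, and $\lambda\in\ess(M)$. Since $\ess(M)$ is closed, it contains $K\D$.

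Conversely, let $\lambda\in\ess(M)$, and let $u^{(n)}$ be a sequence as in Lemma \ref{weyl}. It is bounded in $H^1$. The supports of the functions $u^{(n)}_\alpha$ also leave every ball. So there are integers $k_n\to\infty$ such that these functions vanish on the sets $D_\alpha$ of the special bundles with $k<k_n$. Combining \eqref{N2} for $\theta=0$, Proposition \ref{hardy} and (c), we obtain
$$
1=\|u^{(n)}\|_2^2\le C\sum_{k\ge k_n}\sum_i(u^{(n)},\phi_{k,i})^2+o(1).
$$
On the other hand,
$$
(\lambda-\lambda_{k,i})(u^{(n)},\phi_{k,i})=\big((\Delta+\lambda)u^{(n)},\phi_{k,i}\big)-\big(u^{(n)},(\Delta+\lambda_{k,i})\phi_{k,i}\big).
$$
By Bessel's inequality and (b),
$$
\sum_{k\ge k_n}\sum_i(\lambda-\lambda_{k,i})^2(u^{(n)},\phi_{k,i})^2\le4\|(\Delta+\lambda)u^{(n)}\|_2^2+2\|u^{(n)}\|_{H^1}^2\sum_{k\ge k_n}n_k\eps_k^2\longrightarrow0 .
$$
Hence $\inf_{k\ge k_n,\,i}|\lambda-\lambda_{k,i}|\to0$. By \eqref{eig}, $\lambda$ belongs to the closed set $K\D$. This proves Theorem \ref{thm2}. \qed

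\section*{Appendix: a universal bound on the gaps}

We prove Proposition \ref{gap}. The argument is the commutator method of \cite{PPW,Cheng,HS}, applied to a Weyl sequence.

Let $H=-\Delta$, and let $u_j$ be as in Lemma \ref{weyl}. For $\xi\in\R^n$ put $v_j=e^{i\langle\xi,x\rangle}u_j$. The coordinate functions are harmonic on $M$, so
$$
(H-\lambda)v_j=e^{i\langle\xi,x\rangle}\big(-2i\langle\xi,\nabla u_j\rangle+|\xi^\top|^2u_j\big)+o(1)\qquad\text{in }L^2 .
$$
The negative part of $(H-\lambda)(H-\lambda')$ is a compact operator, because the spectrum in $(\lambda,\lambda')$ is discrete and the polynomial vanishes at the endpoints. Since $v_j\to0$ weakly,
$$
(\lambda'-\lambda)\big((H-\lambda)v_j,v_j\big)\le\|(H-\lambda)v_j\|_2^2+o(1).
$$
As $u_j$ is real, this gives
$$
(\lambda'-\lambda)\int|\xi^\top|^2u_j^2\le4\int\langle\xi,\nabla u_j\rangle^2+|\xi|^4+o(1).
$$
Sum over an orthogonal basis of vectors $\xi$ of length $t$, and use $\int|\nabla u_j|^2\to\lambda$. We get $(\lambda'-\lambda)mt^2\le4\lambda t^2+nt^4$. Letting $t\to0$ proves the proposition. \qed

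\end{document}
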